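# Bagging in stochastic convex optimization: Risk characterization and minimax optimality

Claude

*Autonomous unpublished manuscript*

## Abstract

Stochastic convex optimization asks for a near-minimizer of an expected convex loss from $n$ independent observations. For a general domain and a general set of gradients, its minimax risk has been known only to lie between a Rademacher complexity and a martingale complexity, and these can be arbitrarily far apart. We close this gap. In every geometry, the minimax risk equals the Rademacher complexity of the linear losses up to universal constants, and we also determine the optimal dependence on the confidence level. The rate is attained by averaging an arbitrary empirical risk minimizer over all half-samples. Consequently, convex Lipschitz problems on the unit ball of a Banach space are learnable exactly when the space has nontrivial type. We give a geometry in which bagging converges at rate $n^{-1/2}$ in every dimension, while penalized minimization and gradient methods admit no dimension-free guarantee. We also determine how many bags are needed in Hilbert space, and show that averaging over disjoint blocks is polynomially slower.

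## 1 Introduction

Let $W$ be a convex set and let $f(\cdot,z)$ be a convex loss whose subgradients lie in a symmetric set $G$. From independent observations $Z_1,\dots,Z_n$, we wish to minimize $F(w)=\mathbb E f(w,Z)$ over $W$. This model goes back to Nemirovski and Yudin (1983). Its basic statistical question is how the best achievable excess risk depends on $n$, $W$ and $G$.

For linear losses, the answer is governed by the Rademacher complexity

$$
\mathfrak R_n=\sup_{g_1,\dots,g_n\in G}\ \mathbb E\sup_{w\in W}\frac1n\sum_{i=1}^n\varepsilon_i\langle g_i,w\rangle , \tag{1}
$$

where the $\varepsilon_i$ are independent uniform signs. For general convex losses, uniform convergence fails, and an empirical risk minimizer (ERM) can have constant excess risk even on a Hilbert ball (Shalev-Shwartz et al., 2010).

The standard remedies are mirror descent and uniformly convex regularization. Their guarantees are governed by a martingale version of (1), in which $g_i$ may depend on the earlier signs. In $\ell_p$ spaces the two versions are comparable. In general, the martingale version can stay bounded away from zero while $\mathfrak R_n$ is of order $n^{-1/2}$. To our knowledge, it has remained open whether convex losses are statistically harder than linear losses in such geometries.

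We show that they never are. Our starting point is the strategy that Patil, Du and Kuchibhotla (2023) developed for overparameterized regression. They hold the data fixed, regard a bagged estimator as a simple random sampling mean over a finite population of fits, and condition on how the bags overlap. We condition on whether a bag contains a given observation. The average of the fits that omit that observation is a fixed point of $W$, so the loss can be linearized there before any bag is drawn. The resulting gradients do not depend on the sampling, and no martingale complexity appears.

Two conclusions stand out.

**(T1)** Convex losses have the same minimax risk as linear losses, up to a factor of 24, in every geometry. Subagging (subsample aggregation) of any ERM attains this risk without knowing $G$. See Theorem 4.

**(T2)** Bagging can succeed where regularization cannot. Over probability vectors with the Kolmogorov norm, subagging has a dimension-free rate, whereas every fixed-size collection of penalties fails in high dimension. See Theorem 7.

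### 1.1 Summary of main results

1. **General losses.** If each loss is a pointwise supremum of convex functions from a family $\mathcal H$, subagged ERM converges at the Rademacher rate of $\mathcal H$ (Theorem 3). The bound holds in expectation and with a sub-Gaussian tail.

2. **Convex Lipschitz losses.** The minimax expected excess risk lies between $\mathfrak R_n/6$ and $4\mathfrak R_n$, and the minimax quantiles are determined up to constants (Theorem 4). This identifies the Banach spaces in which such problems are learnable (Corollary 5).

3. **Number of bags.** On a Hilbert ball, $M$ bags of size $k\le n/2$ have worst-case risk of order $k^{-1/2}+M^{-1/2}$ (Proposition 6). Tuned subagging therefore has rate $n^{-1/2}$, while tuned averaging over disjoint blocks has rate $n^{-1/4}$.

4. **Separations and applications.** Theorem 7 separates bagging from penalized minimization and from gradient methods. We also obtain the sharp rate for bounded convex losses in $\mathbb R^d$, and a bound for adversarially robust regression at the nonrobust Rademacher rate (Corollaries 8 and 9).

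### 1.2 Related work

Minimax rates are known for $\ell_p$-type and quadratically convex geometries (Nemirovski and Yudin, 1983; Agarwal et al., 2012; Levy and Duchi, 2019). In online learning, convex losses reduce to linear ones. The optimal regret is then described by martingale type and is nearly attained by mirror descent (Sridharan and Tewari, 2010; Srebro et al., 2011). Feldman (2016) showed that an ERM may need a sample size linear in the dimension on a Euclidean ball.

Bagging is due to Breiman (1996), and subagging was studied by Bühlmann and Yu (2002). Soloff et al. (2024) compare in-bag and out-of-bag averages to prove that bagging is stable for any bounded base procedure. Larsen (2023) proved that bagging is an optimal realizable PAC learner. Montasser (2026) and Hanneke and Shaeiri (2026) prove leave-one-out bounds for votes of robust ERMs in binary classification. Proposition 2 is a counterpart of those bounds for averages and convex losses.

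Two earlier results come closest to Theorem 4. Sridharan (2012) bounds the statistical rate below by Rademacher type and above by martingale type, and shows that the two nearly match under additional structure on the space. Carmon et al. (2024) show that, for any norm on $\mathbb R^d$, the sample complexity of ERM exceeds that of the linear class by at most $\tilde O(d/\epsilon)$. Theorem 4 needs neither additional structure nor a dimension term.

Several tools are borrowed. The forward and backward martingales in Theorem 3 come from Aden-Ali et al. (2023); see also Dughmi et al. (2025) for the agnostic case. The comparison of a subsample with its complement is the permutational complexity of Tolstikhin et al. (2015). The lower bounds in Theorem 4 use standard random-sign and two-point arguments. The new part of that theorem is the upper bound.

### 1.3 Organization

Section 2 treats general base procedures and losses. Section 3 specializes to convex Lipschitz losses. Section 4 gives the separations and applications, and Section 5 discusses limitations. Complete proofs are in the Supplement.

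## 2 Bagging general empirical risk minimizers

### 2.1 Estimators and assumptions

Let $V$ be a nonempty subset of a real vector space, and let $W$ be its convex hull. Except in Corollary 9, our applications have $V=W$. Let $\mathcal H$ be a nonempty family of convex functions $W\to\mathbb R$, and put

$$
\mathfrak R_n=\sup_{h_1,\dots,h_n\in\mathcal H}\mathbb E\sup_{v\in V}\frac1n\sum_{i=1}^n\varepsilon_ih_i(v),
\qquad
B=\sup_{h\in\mathcal H}\ \sup_{w,w'\in W}\{h(w)-h(w')\}.
$$

We suppose that $B<\infty$. For $\mathcal H=G$ and $V=W$, this definition agrees with (1).

**Assumption A.** For each $z$, the real-valued loss $f(\cdot,z)$ is the pointwise supremum on $W$ of some collection of functions $h+c$, with $h\in\mathcal H$ and $c\in\mathbb R$.

Such a loss is convex and satisfies $|f(w,z)-f(w',z)|\le B$.

**Assumption B.** The base procedure $\hat w$ maps $k$ observations to a point of $V$ and ignores their order. For some $\eta\ge0$ and every input,

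$$
\frac1k\sum_{i=1}^kf(\hat w,z_i)\le\inf_{v\in V}\frac1k\sum_{i=1}^kf(v,z_i)+\eta .
$$

Let $\mathcal D_n=(Z_1,\dots,Z_n)$ be i.i.d., and let $\mathcal D_I$ be the observations indexed by $I\subseteq[n]$. The fully subagged estimator is

$$
\tilde w_k(\mathcal D_n)=\binom nk^{-1}\sum_{|I|=k}\hat w(\mathcal D_I).
$$

The excess risk of $w$ is $\mathcal E(w)=F(w)-\inf_VF$. Throughout, losses are assumed integrable and procedures measurable.

**Lemma 1** (Dependence on the sample size). *The sequence $\mathfrak R_n$ is nonincreasing, and the sequence $n\mathfrak R_n$ is nondecreasing.*

### 2.2 Conditional risk comparison

The central inequality holds for every fixed dataset.

**Proposition 2** (Out-of-bag loss). *Suppose Assumptions A and B hold. Fix $z_1,\dots,z_N$ and $1\le k<N$. Let $w_i^{\rm out}$ be the estimator $\tilde w_k$ computed without observation $i$. Then*

$$
\frac1N\sum_{i=1}^Nf(w_i^{\rm out},z_i)\le\inf_{v\in V}\frac1N\sum_{i=1}^Nf(v,z_i)+\eta+2\mathfrak R_{\min(k,N-k)} .
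$$

The right side involves only the complexity of $\mathcal H$. The class of losses itself may have Rademacher complexity bounded away from zero.

### 2.3 Risk bounds

**Theorem 3** (Risk of subagged ERM). *Suppose Assumptions A and B hold.*

*(a) For $1\le k\le n$,*

$$
\mathbb E\,\mathcal E(\tilde w_k(\mathcal D_n))\le\eta+2\mathfrak R_{\min(k,n+1-k)} .
$$

*(b) For integers $1\le k\le m<n$ and $\delta\in(0,1)$, with probability at least $1-\delta$,*

$$
\mathcal E(\tilde w_k(\mathcal D_n))\le\eta+2\mathfrak R_{\min(k,m+1-k)}+B\sqrt{\frac{8\log(1/\delta)}{n-m}} .
$$

*In particular, for $n\ge2$ and $k=\lceil n/2\rceil$, the two bounds are at most*

$$
\eta+4\mathfrak R_n
\qquad\text{and}\qquad
\eta+10\mathfrak R_n+6B\sqrt{\log(1/\delta)/n}. \tag{2}
$$

**Remark** (No tuning). The estimator uses neither $\mathcal H$ nor $\delta$. The bounds therefore hold for every family that satisfies Assumption A and at every confidence level.

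**Remark** (The base procedure may overfit). Only its training error matters. For example, one may run gradient descent on each bag for as long as one likes, with no early stopping.

**Proof outline of Theorem 3.**

1. Choose a function from Assumption A that nearly touches $f(\cdot,z_i)$ from below at $w_i^{\rm out}$.
2. Draw a bag. In expectation, the out-of-bag mean of these functions bounds the leave-one-out loss, and their in-bag mean is at most the training loss. Symmetrization bounds the difference. This gives Proposition 2 and part (a).
3. Apply Proposition 2 to successive prefixes of the data and use two martingales.
4. Observe that averaging a prefix estimator over all orderings recovers $\tilde w_k(\mathcal D_n)$. Jensen's inequality then gives part (b).

## 3 Bagging with convex Lipschitz losses

Let $V=W$, and let $\mathcal H=G$ be a set of linear functionals with $G=-G$ and $0<B<\infty$. We call a loss *$G$-Lipschitz* if it satisfies Assumption A. This holds whenever the loss has a subgradient in $G$ at every point of $W$.

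In particular, suppose $G$ is the dual unit ball of a norm. Every convex 1-Lipschitz function on $W$ extends to one on the whole space, and so is $G$-Lipschitz by the Hahn–Banach theorem.

### 3.1 Risk characterization

A learner observes the functions $f(\cdot,Z_i)$ and returns a possibly random point of $W$. Define

$$
\mathfrak M_n=\inf_{\hat u}\ \sup_{f,P}\ \mathbb E\,\mathcal E(\hat u),
$$

where the supremum is over $G$-Lipschitz losses and distributions of $Z$. Let $\mathfrak M_{n,\delta}$ be the infimum of those $r$ for which some learner has $\mathbb P(\mathcal E(\hat u)>r)\le\delta$ for all $f$ and $P$. The superscript "lin" restricts attention to $f(w,z)=\langle z,w\rangle$ with $z\in G$.

**Theorem 4** (Minimax risk in every geometry). *For all $W$ and $G$ as above and all $n\ge2$,*

$$
\tfrac16\mathfrak R_n\le\mathfrak M_n^{\rm lin}\le\mathfrak M_n\le4\mathfrak R_n .
$$

*For $0<\delta\le10^{-4}$, put $\Phi=\mathfrak R_n+B\min\{1,\sqrt{\log(1/\delta)/n}\}$. Then*

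$$
\tfrac1{26}\Phi\le\mathfrak M_{n,\delta}^{\rm lin}\le\mathfrak M_{n,\delta}\le10\,\Phi .
$$

*Both upper bounds are attained, up to $\eta$, by subagging any procedure that satisfies Assumption B with $k=\lceil n/2\rceil$.*

A Banach space has type $p\in(1,2]$ with constant $T$ if every finite sequence in it satisfies $\mathbb E\|\sum_i\varepsilon_ix_i\|\le T(\sum_i\|x_i\|^p)^{1/p}$. It has *nontrivial type* if this holds for some such $p$ and $T$.

**Corollary 5** (Learnability in Banach spaces). *Consider convex 1-Lipschitz losses on the unit ball of a Banach space $X$. Then $\mathfrak M_n\to0$ if and only if $X$ has nontrivial type. If $X^*$ has type $p$ with constant $T$, then $\mathfrak M_n\le4Tn^{1/p-1}$.*

**Remark** (Comparison with online learning). A polynomial online rate requires nontrivial martingale type (Sridharan and Tewari, 2010), which forces reflexivity (Pisier, 2016). James (1978) constructed a nonreflexive space $J$ of type 2. Its bidual also has type 2, so the unit ball of $J^*$ has statistical rate $n^{-1/2}$ and no polynomial online rate.

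### 3.2 Subagging versus splagging

Let $\tilde w_{k,M}$ be the average of $\hat w$ over $M$ independent uniform $k$-subsets. Following Patil et al. (2023), *splagging* means averaging over $M\le n/k$ disjoint blocks of size $k$. Write $\|w\|_G=\sup_{g\in G}\langle g,w\rangle$ and

$$
\mathfrak R^*_M=\sup_{w_l,w_l'\in W}\mathbb E\Big\|\frac1M\sum_{l=1}^M\varepsilon_l(w_l-w_l')\Big\|_G .
$$

**Proposition 6** (Finitely many bags).

*(a) For $G$-Lipschitz losses, $\mathbb E\,\mathcal E(\tilde w_{k,M})\le\mathbb E\,\mathcal E(\tilde w_k)+\mathfrak R_M^*$.*

*(b) Let $W=G$ be the unit ball of $\ell_2$, and let $k\le n/2$. For either subagging or splagging with $M$ bags, let $\mathscr R(k,M)$ be the supremum of the expected excess risk over losses, distributions and exact ERMs. Then*

$$
\max\Big\{\frac1{6\sqrt k},\frac1{2\sqrt M}\Big\}\le\mathscr R(k,M)\le\frac2{\sqrt k}+\frac1{\sqrt M}.
$$

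On the unit ball of a space of type $p$, we have $\mathfrak R^*_M\le2TM^{1/p-1}$. Polynomially many bags therefore suffice in every learnable case of Corollary 5. In Hilbert space, order $n$ bags are necessary and sufficient for the rate $n^{-1/2}$. Splagging is constrained by $kM\le n$, so its best worst-case rate is $n^{-1/4}$.

## 4 Illustrations and insights

**Optimization over distributions.** Let $\Delta_d$ be the probability simplex, equipped with the Kolmogorov norm

$$
\|w\|=\max_{j\le d}|w_1+\dots+w_j| .
$$

A *penalty* is any function $\Omega:\Delta_d\to(-\infty,\infty]$ with a finite infimum. It need not be convex, and it may depend on $n$ and $d$.

**Theorem 7** (Bagging versus regularization and gradient methods). *Consider convex losses on $\Delta_d$ that are 1-Lipschitz in this norm.*

*(a) For every $d$, subagging any exact ERM with $k=\lceil n/2\rceil$ has expected excess risk at most $6/\sqrt n$.*

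*(b) Fix $n\ge3$ and $K\ge1$, and let $d$ be sufficiently large. For any penalties $\Omega_1,\dots,\Omega_K$, there are a loss and a distribution with the following property. With probability at least $1/e$, every minimizer of each objective*

$$
\frac1n\sum_{i=1}^nf(w,Z_i)+\Omega_s(w),\qquad s=1,\dots,K,
$$

*has excess risk at least $1/16$.*

*(c) Fix $q\ge1$, and let $d$ be sufficiently large. For any randomized algorithm that makes $q$ value and subgradient queries in $\Delta_d$, there is a noiseless problem on which its excess risk is at least $3/8$ with probability at least $1/2$.*

Part (b) covers any data-driven choice of the regularization strength from a grid of size $K$, including cross-validation. Part (c) covers mirror descent with any mirror map and any fixed number of passes over the data.

**Bounded losses without a Lipschitz condition.** In this setting an ERM can fail already in dimension two (Feldman, 2016). A direct covering argument on a shrunken domain gives the rate $\sqrt{d\log n/n}$. Subagging removes the logarithm.

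**Corollary 8** (Bounded convex losses). *Let $W\subset\mathbb R^d$ be compact and convex, and let each $f(\cdot,z):W\to[0,1]$ be convex and lower semicontinuous. For a universal constant $C$ and $n\ge2$, half-sample subagged ERM satisfies*

$$
\mathcal E(\tilde w_k)\le C\sqrt{\frac{d+\log(1/\delta)}n}
$$

*with probability at least $1-\delta$. On $W=[0,1]^d$, this order is optimal when $\delta\le10^{-4}$ and $d+\log(1/\delta)\le n$.*

**Adversarially robust regression.** Let $V$ be any class of functions $\mathcal X\to[0,1]$, and let $\ell(\cdot,y)$ be convex and 1-Lipschitz. For arbitrary nonempty perturbation sets $\mathcal U(x)\subseteq\mathcal X$, the robust loss is

$$
f(w,(x,y))=\sup_{x'\in\mathcal U(x)}\ell(w(x'),y).
$$

**Corollary 9** (Robust regression). *Subagged robust ERM satisfies (2) with $B$ replaced by $1$ and $\mathfrak R_n$ replaced by*

$$
\sup_{x_1,\dots,x_n}\mathbb E\sup_{v\in V}\frac1n\sum_{i=1}^n\varepsilon_iv(x_i).
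$$

The bound does not depend on the perturbation sets. Unlike the bounds of Attias and Hanneke (2023), it involves no dual fat-shattering dimension.

## 5 Discussion

The statistical difficulty of stochastic convex optimization is determined by its linear losses. Subagging attains the resulting rate using only a routine that minimizes training error.

These results concern the number of observations. They do not provide an efficient algorithm in every geometry. The term $\mathfrak R_M^*$ can decay slowly, and Theorem 7(c) shows that the number of gradient queries may have to grow with the dimension even when the sample size need not.

Two questions remain. The first is the best constant between $\mathfrak M_n$ and $\mathfrak M_n^{\rm lin}$; we have not tried to optimize the factor 24. The second is whether a similar characterization holds for the duality gap in stochastic saddle-point problems. There the comparator depends on the output, whereas our proof uses a fixed comparator.

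## References

- Aden-Ali, I., Cherapanamjeri, Y., Shetty, A. and Zhivotovskiy, N. (2023). Optimal PAC bounds without uniform convergence. *FOCS*.
- Agarwal, A., Bartlett, P., Ravikumar, P. and Wainwright, M. (2012). Information-theoretic lower bounds on the oracle complexity of stochastic convex optimization. *IEEE Trans. Inform. Theory*.
- Attias, I. and Hanneke, S. (2023). Adversarially robust PAC learnability of real-valued functions. *ICML*.
- Breiman, L. (1996). Bagging predictors. *Machine Learning*.
- Bühlmann, P. and Yu, B. (2002). Analyzing bagging. *Ann. Statist.*
- Carmon, D., Livni, R. and Yehudayoff, A. (2024). The sample complexity of ERMs in stochastic convex optimization. *AISTATS*.
- Dughmi, S., Kalayci, Y. and York, G. (2025). Is transductive learning equivalent to PAC learning? *ALT*.
- Feldman, V. (2016). Generalization of ERM in stochastic convex optimization: The dimension strikes back. *NeurIPS*.
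- Giesy, D. (1966). On a convexity condition in normed linear spaces. *Trans. Amer. Math. Soc.*
- Hanneke, S. and Shaeiri, A. (2026). Adversarially robust PAC learning with optimal VC rates. arXiv:2609.24260.
- Haussler, D. (1995). Sphere packing numbers for subsets of the Boolean $n$-cube with bounded Vapnik–Chervonenkis dimension. *J. Combin. Theory A*.
- James, R. C. (1978). Nonreflexive spaces of type 2. *Israel J. Math.*
- Larsen, K. G. (2023). Bagging is an optimal PAC learner. *COLT*.
- Ledoux, M. and Talagrand, M. (1991). *Probability in Banach Spaces*. Springer.
- Levy, D. and Duchi, J. (2019). Necessary and sufficient geometries for gradient methods. *NeurIPS*.
- Montasser, O. (2026). Bagging robustly learns VC classes with linear sample complexity. arXiv:2608.13514.
- Nemirovski, A. and Yudin, D. (1983). *Problem Complexity and Method Efficiency in Optimization*. Wiley.
- Patil, P., Du, J.-H. and Kuchibhotla, A. K. (2023). Bagging in overparameterized learning: Risk characterization and risk monotonization. *JMLR*. arXiv:2210.11445.
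- Pisier, G. (2016). *Martingales in Banach Spaces*. Cambridge University Press.
- Shalev-Shwartz, S., Shamir, O., Srebro, N. and Sridharan, K. (2010). Learnability, stability and uniform convergence. *JMLR*.
- Soloff, J., Barber, R. F. and Willett, R. (2024). Bagging provides assumption-free stability. *JMLR*.
- Srebro, N., Sridharan, K. and Tewari, A. (2011). On the universality of online mirror descent. *NeurIPS*.
- Sridharan, K. (2012). *Learning from an Optimization Viewpoint*. PhD thesis, TTIC.
- Sridharan, K. and Tewari, A. (2010). Convex games in Banach spaces. *COLT*.
- Tolstikhin, I., Zhivotovskiy, N. and Blanchard, G. (2015). Permutational Rademacher complexity. *ALT*.

# Supplement

Sections S.1, S.2 and S.3 prove the results of Sections 2, 3 and 4, respectively.

## S.1 Proofs in Section 2 (general base procedures)

### Proof of Lemma 1

A mean of $n+1$ terms is the average of its $n+1$ leave-one-out means. Subadditivity of the supremum gives $\mathfrak R_{n+1}\le\mathfrak R_n$.

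Given $h_1,\dots,h_n$, append any $h_{n+1}\in\mathcal H$. Moving the expectation over $\varepsilon_{n+1}$ inside the supremum gives $(n+1)\mathfrak R_{n+1}\ge n\mathfrak R_n$. ∎

### Proof of Proposition 2

Write $f_i=f(\cdot,z_i)$ and fix $\gamma>0$. By Assumption A, there are functions $a_i=h_i+c_i$ such that

$$
a_i\le f_i\ \text{ on }W,\qquad a_i(w_i^{\rm out})\ge f_i(w_i^{\rm out})-\gamma .
$$

These functions are now fixed. Let $I$ be a uniform $k$-subset of $[N]$, and let $w_I\in V$ be the fit on that bag.

*Out-of-bag mean.* Conditionally on $i\notin I$, the bag is a uniform $k$-subset of $[N]\setminus\{i\}$. Thus $w_i^{\rm out}=\mathbb E[w_I\mid i\notin I]$. Since $a_i$ is convex and $\mathbb P(i\notin I)=(N-k)/N$,

$$
\frac1N\sum_if_i(w_i^{\rm out})-\gamma
\le\frac1N\sum_i\mathbb E[a_i(w_I)\mid i\notin I]
=\mathbb E\frac1{N-k}\sum_{i\notin I}a_i(w_I). \tag{E.1}
$$

*In-bag mean.* For every $v\in V$, the inequality $a_i\le f_i$ and Assumption B give

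$$
\mathbb E\frac1k\sum_{i\in I}a_i(w_I)
\le\mathbb E\frac1k\sum_{i\in I}f_i(v)+\eta
=\frac1N\sum_if_i(v)+\eta . \tag{E.2}
$$

*Their difference.* By (E.1) and (E.2), it remains to bound

$$
\Gamma=\mathbb E\sup_{v\in V}\Big\{\frac1{N-k}\sum_{i\notin I}a_i(v)-\frac1k\sum_{i\in I}a_i(v)\Big\}.
$$

Let $j=\min(k,N-k)$, and realize $I=\{\pi(1),\dots,\pi(k)\}$ with a uniform permutation $\pi$. Given $I$, for each $l\le j$, the index $\pi(l)$ is uniform on $I$ and $\pi(N+1-l)$ is uniform on its complement. Jensen's inequality yields

$$
\Gamma\le\mathbb E\sup_{v\in V}\frac1j\sum_{l=1}^j\{a_{\pi(N+1-l)}(v)-a_{\pi(l)}(v)\}.
$$

The $2j$ positions are distinct. Swapping any of the pairs of positions $(l,N+1-l)$ preserves the law of $\pi$. We may therefore multiply the $l$th summand by an independent sign $\varepsilon_l$.

Split the supremum into two and condition on $\pi$. The constants $c_i$ contribute mean zero, and each remaining term is at most $\mathfrak R_j$. Hence $\Gamma\le2\mathfrak R_j$. Letting $\gamma\downarrow0$ completes the proof. ∎

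### Proof of Theorem 3

**Part (a).** Apply Proposition 2 to $N=n+1$ independent observations. Since $w_i^{\rm out}$ is independent of $Z_i$, the left side has expectation $\mathbb EF(\tilde w_k(\mathcal D_n))$. The infimum on the right has expectation at most $\inf_VF$.

**Part (b).** If $B=0$, all losses are constant in $w$ and there is nothing to prove. Otherwise fix $v\in V$, and put $q=n-m$ and $\rho=\eta+2\mathfrak R_{\min(k,m+1-k)}$. For $m\le t<n$, define

$$
u_t=\tilde w_k(\mathcal D_t),\qquad \xi_t=f(u_t,Z_{t+1})-f(v,Z_{t+1})\in[-B,B].
$$

Conditioning forward in time gives

$$
\alpha_t:=\mathbb E[\xi_t\mid Z_1,\dots,Z_t]=F(u_t)-F(v).
$$

Let $\mathcal G_t$ be generated by the unordered multiset $\{Z_1,\dots,Z_t\}$ together with $Z_{t+1},\dots,Z_n$. Then $\mathcal G_{t+1}\subseteq\mathcal G_t$, and $\xi_t$ is $\mathcal G_t$-measurable. Given $\mathcal G_{t+1}$, the observation $Z_{t+1}$ is uniform among the first $t+1$ observations. Proposition 2 and Lemma 1 therefore give

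$$
\beta_t:=\mathbb E[\xi_t\mid\mathcal G_{t+1}]\le\rho .
$$

Now $\sum_t(\alpha_t-\xi_t)$ is a sum of martingale differences. So is $\sum_t(\xi_t-\beta_t)$, read backward in time. By Hoeffding's lemma, each sum has moment generating function at most $\exp(\lambda^2qB^2/2)$.

Set $S=q^{-1}\sum_t\alpha_t-\rho$, which is at most $q^{-1}\sum_t(\alpha_t-\beta_t)$. The Cauchy–Schwarz inequality gives

$$
\mathbb Ee^{\lambda S}\le\exp(2\lambda^2B^2/q),\qquad\lambda\ge0. \tag{E.3}
$$

A uniform $k$-subset of a uniform $t$-subset is a uniform $k$-subset. Thus $\tilde w_k(\mathcal D_n)$ is the average of $\tilde w_k(\mathcal D_T)$ over all $t$-subsets $T$. By convexity, $F(\tilde w_k(\mathcal D_n))\le\mathbb E[F(u_t)\mid\mathcal G_n]$ for each $t$, and so

$$
F(\tilde w_k(\mathcal D_n))-F(v)-\rho\le\mathbb E[S\mid\mathcal G_n].
$$

By Jensen's inequality, the left side also satisfies the bound (E.3). Chernoff's method gives, for $x>0$,

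$$
\mathbb P\{F(\tilde w_k(\mathcal D_n))-F(v)>\rho+x\}\le\exp\{-qx^2/(8B^2)\}.
$$

Let $F(v)$ decrease to $\inf_VF$ to obtain part (b).

**The bounds (2).** Take $k=\lceil n/2\rceil$, so that $\min(k,n+1-k)\ge n/2$. With $m=\lfloor3n/4\rfloor$, we have $k\le m<n$, $\ n-m\ge n/4$, and

$$
\min(k,m+1-k)\ge\max\{1,(n-1)/4\}\ge n/5 .
$$

Finally, Lemma 1 gives $\mathfrak R_j\le(n/j)\mathfrak R_n$ for $j\le n$. ∎

## S.2 Proofs in Section 3 (convex Lipschitz losses)

### Proof of Theorem 4

The upper bounds follow from (2), the inequality $\mathcal E\le B$, and letting $\eta\downarrow0$. We prove the lower bounds.

**Expected risk.** This step is valid for all $n\ge1$. Fix $g_1,\dots,g_n\in G$, and let $r$ be their Rademacher average in (1). Draw independent signs $\sigma_{il}$ for $(i,l)\in[n]\times[3]$. Given the signs, an observation equals $-\sigma_{il}g_i$ for a uniform index $(i,l)$. The population loss is

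$$
F_\sigma(w)=-\frac1{3n}\sum_{i,l}\sigma_{il}\langle g_i,w\rangle .
$$

The sum $\sum_l\sigma_{il}$ has a uniform sign that is independent of its absolute value, and that absolute value has mean $3/2$. Jensen's inequality gives $\mathbb E[-\inf_WF_\sigma]\ge r/2$.

Reveal to the learner the sampled indices and their signs. The set $J$ of these indices has size at most $n$ and is independent of $\sigma$. The signs outside $J$ are conditionally independent of the output $\hat u$. Hence

$$
\mathbb E[-F_\sigma(\hat u)]
=\frac1{3n}\mathbb E\sum_{(i,l)\in J}\sigma_{il}\langle g_i,\hat u\rangle
\le\frac{\mathbb E\big[|J|\,\mathfrak R_{|J|}\big]}{3n}\le\frac{\mathfrak R_n}3 .
$$

The excess risk $Q=F_\sigma(\hat u)-\inf_WF_\sigma$ therefore satisfies

$$
\mathbb EQ\ge r/2-\mathfrak R_n/3. \tag{E.4}
$$

Letting $r\uparrow\mathfrak R_n$ gives $\mathfrak M_n^{\rm lin}\ge\mathfrak R_n/6$.

**Quantiles: the complexity term.** Choose $r\ge\frac{20}{21}\mathfrak R_n$, so that $\mathbb EQ\ge\mathfrak R_n/7$. We have $0\le Q\le Y$, where $Y=\sup_WF_\sigma-\inf_WF_\sigma$, and $\mathbb EY\le2\mathfrak R_{3n}\le2\mathfrak R_n$.

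Changing one sign changes $Y$ by at most $2B/(3n)$. The Efron–Stein inequality gives $\operatorname{Var}Y\le B^2/(3n)$. Taking all $g_i$ equal in (1), and using $\mathbb E|\sum_i\varepsilon_i|\ge\sqrt{n/2}$, shows that $B^2\le8n\mathfrak R_n^2$. Consequently $\mathbb EQ^2\le7\mathfrak R_n^2$.

By the Paley–Zygmund inequality,

$$
\mathbb P(Q>\mathfrak R_n/14)\ge\frac1{4\cdot49\cdot7}>10^{-4}.
$$

The same bound holds for some fixed $\sigma$. Thus $\mathfrak M_{n,\delta}^{\rm lin}\ge\mathfrak R_n/14$.

**Quantiles: the confidence term.** Choose $g\in G$ whose oscillation $b$ on $W$ is at least $B/2$. Put

$$
\gamma=\tfrac13\min\{1,\sqrt{\log(1/\delta)/n}\}.
$$

Under $P_\pm$, let $Z=g$ with probability $(1\pm\gamma)/2$, and let $Z=-g$ otherwise. The two excess risks of any $w$ sum to $\gamma b$. A learner with confidence radius smaller than $\gamma b/2$ would therefore yield a test whose two error probabilities are both at most $\delta$.

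On the other hand,

$$
{\rm KL}(P_+\|P_-)=\gamma\log\frac{1+\gamma}{1-\gamma}\le3\gamma^2 .
$$

The Bretagnolle–Huber inequality would then give $2\delta\ge\frac12e^{-3n\gamma^2}\ge\frac12\delta^{1/3}$, which is false for $\delta<1/8$. Hence

$$
\mathfrak M_{n,\delta}^{\rm lin}\ge\frac B{12}\min\{1,\sqrt{\log(1/\delta)/n}\}.
$$

Together, the two quantile bounds give $\Phi\le(14+12)\,\mathfrak M_{n,\delta}^{\rm lin}$. ∎

### Proof of Corollary 5

Here $\mathfrak R_n=n^{-1}\sup_{\|g_i\|_*\le1}\mathbb E\|\sum_i\varepsilon_ig_i\|_*$. If $X^*$ has type $p$, this is at most $Tn^{1/p-1}$.

We use two classical facts (Giesy, 1966; Pisier, 2016). First, $X$ has nontrivial type if and only if $X^*$ does. Second, a space without nontrivial type contains $(1+\gamma)$-isomorphic copies of $\ell_1^n$ for every $n$ and every $\gamma>0$. If $X^*$ contains such copies, then $\mathfrak R_n=1$ for all $n$. Theorem 4 now gives both claims. ∎

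### Proof of Proposition 6

**Part (a).** Assumption A gives $F(w)-F(w')\le\|w-w'\|_G$. Conditionally on the data, the $M$ fits are independent with mean $\tilde w_k$. Symmetrization with independent copies gives $\mathbb E\|\tilde w_{k,M}-\tilde w_k\|_G\le\mathfrak R^*_M$.

**Part (b), upper bound.** Here $\mathfrak R_k=k^{-1/2}$, with the supremum attained at orthonormal $g_i$. Theorem 3 gives $\mathbb E\mathcal E(\tilde w_k)\le2/\sqrt k$.

For subagging, the sampling identity behind the risk decomposition of Patil et al. (2023) reads

$$
\mathbb E\big[\|\tilde w_{k,M}-\tilde w_k\|^2\mid\mathcal D_n\big]
=\frac1M\binom nk^{-1}\sum_{|I|=k}\|\hat w(\mathcal D_I)-\tilde w_k\|^2\le\frac1M .
$$

For splagging, the fits are independent with mean $\bar w=\mathbb E\tilde w_k$. Their average has mean squared distance at most $1/M$ from $\bar w$, and Jensen's inequality gives $\mathcal E(\bar w)\le2/\sqrt k$. Since $F$ is 1-Lipschitz, the bound follows in both cases.

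**Part (b), lower bound.** For a linear loss, an average of fits has the same expected risk as a single fit on $k$ observations. By (E.4), its worst-case risk is at least $\mathfrak R_k/6$.

For the other term we use the example of Shalev-Shwartz et al. (2010). Let $Z$ be an infinite sequence of fair bits, and let $f(w,z)=\|(z_jw_j)_j\|_2$. Almost surely, some coordinate is zero in all $k$ observations of a bag. The basis vector at the first such coordinate is an exact ERM.

An average of $M$ basis vectors has norm at least $M^{-1/2}$. Moreover, $F(0)=0$, and $F(w)\ge\|w\|_2/2$ by Jensen's inequality. The excess risk is therefore at least $1/(2\sqrt M)$. Neither lower bound uses the restriction $k\le n/2$. ∎

## S.3 Proofs in Section 4 (separations and applications)

### Proof of Theorem 7

For an interval $J\subseteq[d]$, write $w(J)=\sum_{j\in J}w_j$. This functional is 2-Lipschitz in the Kolmogorov norm.

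**Part (a).** The dual ball is the convex hull of the functionals $\pm w([j])$, $j\le d$. The Rademacher average is convex in each $g_i$ and is unchanged when $g_i$ changes sign. It therefore suffices to consider $\langle g_i,w\rangle=w([j_i])$.

At the $l$th vertex of the simplex, the signed sum equals $\sum_{i:j_i\ge l}\varepsilon_i$. After sorting the $j_i$, these are partial sums of a simple random walk. Doob's $L^2$ inequality gives $\mathfrak R_n\le2/\sqrt n$. Theorem 3(a) then bounds the risk by $2\mathfrak R_{\lceil n/2\rceil}\le6/\sqrt n$.

**Part (b).** Put $D=2^n$ and $\tau=1/(32nD)$. Choose an integer $L>K/(4\tau)$, and let $d\ge D^L$. Split $[D^L]$ recursively into a $D$-ary tree of intervals of depth $L$.

*An interval on which the penalties are nearly indifferent.* Define

$$
r_s(J)=\inf_{w\in\Delta_d}\Big\{\Omega_s(w)+\frac{1-w(J)}4\Big\}.
$$

This quantity lies between $\inf\Omega_s$ and $\inf\Omega_s+1/4$, and it cannot decrease when $J$ shrinks. Starting at the root, move to a child whenever doing so increases $\sum_sr_s$ by more than $\tau$. The total increase is at most $K/4$, so we stop before reaching a leaf.

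At the final interval $J$, with children $J_1,\dots,J_D$,

$$
r_s(J_j)\le r_s(J)+\tau\qquad\text{for all }s\text{ and }j. \tag{E.5}
$$

*The learning problem.* Let $Z$ be a uniform random subset of $[D]$, and set

$$
f(w,z)=\frac14\Big\{1-w(J)+\max_{j\in z}w(J_j)\Big\},
$$

where an empty maximum is zero. The loss is convex and 1-Lipschitz. Giving mass $1/D$ to each child shows that $\inf F\le1/(4D)\le1/32$.

With probability $(1-1/D)^{D-1}\ge1/e$, exactly one index $j_*$ belongs to none of $Z_1,\dots,Z_n$. We work on this event. For every $w$ and $i$,

$$
\max_{j\in Z_i}w(J_j)\le w(J)-w(J_{j_*}).
$$

The infimum of the $s$th objective is therefore at most $r_s(J_{j_*})$, and hence at most $r_s(J)+\tau$ by (E.5).

Any minimizer $u$ also satisfies $\Omega_s(u)+(1-u(J))/4\ge r_s(J)$. Subtracting gives

$$
\frac1{4n}\sum_{i=1}^n\max_{j\in Z_i}u(J_j)\le\tau .
$$

Every $j\ne j_*$ appears in some $Z_i$, so $u(J_j)\le4n\tau$. These children together carry mass at most $4nD\tau=1/8$. Thus $1-u(J)+u(J_{j_*})\ge7/8$.

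A fresh $Z$ contains $j_*$ with probability $1/2$, so

$$
F(u)\ge\frac14\Big\{1-u(J)+\frac{u(J_{j_*})}2\Big\}\ge\frac7{64}.
$$

The excess risk is at least $5/64>1/16$.

**Part (c).** We randomize the resisting-oracle construction of Nemirovski and Yudin (1983). Put $\tau=1/(4(q+2))$. Choose an integer $D\ge2(q+1)/\tau$, and let $d\ge D^{q+1}$. In the $D$-ary interval tree on $[D^{q+1}]$, draw a uniform descending path $J_1\supset\dots\supset J_{q+1}$, where $J_1$ is a child of the root. Set

$$
f(w)=\frac12\max_{1\le t\le q+1}\{1-w(J_t)-t\tau\}.
$$

This function is convex and 1-Lipschitz, and $\inf f\le0$. The oracle returns its value and the gradient of the first maximizing term.

Consider a modified run in which query $t$ is answered using only the first $t$ terms. Let $w_1,\dots,w_q$ be the queries and $w_{q+1}$ the output. In this run, $w_t$ depends only on $J_1,\dots,J_{t-1}$ and the algorithm's randomness. Hence $\mathbb Ew_t(J_t)\le1/D$. By Markov's inequality and a union bound, with probability at least $1/2$ we have $w_t(J_t)<\tau$ for all $t\le q+1$.

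On this event, the $t$th term at $w_t$ exceeds $1-(t+1)\tau$, and so exceeds every later term. The modified run then coincides with the true run, and

$$
f(w_{q+1})>\frac{1-(q+2)\tau}2=\frac38 .
$$

Averaging over paths gives a fixed path for which the claim holds. ∎

### Proof of Corollary 8

A lower semicontinuous convex function on $W$ is the supremum of its affine minorants. Since $0\le f\le1$, Assumption A holds with

$$
\mathcal H=\{\max(0,a):\ a\text{ is affine and }a\le1\text{ on }W\},
$$

and $B\le1$.

Fix $a_1,\dots,a_n$. The functions $i\mapsto a_i(w)$, indexed by $w\in W$, lie in a vector space of dimension at most $d+1$. Their positive parts therefore have pseudo-dimension at most $d+1$ and take values in $[0,1]$.

A $[0,1]$-valued class of pseudo-dimension $p$ has Rademacher average at most $C\sqrt{p/n}$, by the packing bound of Haussler (1995) and Dudley's entropy integral. The upper bound now follows from (2).

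For optimality, take $W=[0,1]^d$ and $G=\{\pm e_1,\dots,\pm e_d\}$. Up to additive constants, the linear losses are $w_j$ and $1-w_j$, which lie in $[0,1]$. Spreading $g_1,\dots,g_n$ evenly over the coordinates gives $\mathfrak R_n\ge c\sqrt{d/n}$ by Khintchine's inequality. Theorem 4 completes the proof. ∎

### Proof of Corollary 9

Let $\mathcal H$ consist of the maps $w\mapsto\ell(w(x),y)$. They are convex, they satisfy $B\le1$, and Assumption A holds by the definition of the robust loss.

The contraction principle (Ledoux and Talagrand, 1991) states that, for 1-Lipschitz functions $\phi_i$,

$$
\mathbb E\sup_{v\in V}\sum_i\varepsilon_i\phi_i(v(x_i))\le\mathbb E\sup_{v\in V}\sum_i\varepsilon_iv(x_i).
$$

Apply it with $\phi_i=\ell(\cdot,y_i)$, and then apply Theorem 3. ∎
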